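\documentclass[11pt]{article}
\usepackage[textwidth=5.5in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{plain}[theorem]{}
\newtheorem*{nt}{Notes}

\newcommand{\one}{\mathbf{1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\mathbb{Q}_l}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\MM}{\mathcal{MM}}
\newcommand{\Mrat}{\mathcal{M}_{\mathrm{rat}}}
\newcommand{\Mhom}{\mathcal{M}_{\mathrm{hom}}}
\newcommand{\Mnum}{\mathcal{M}_{\mathrm{num}}}
\newcommand{\DM}{\mathrm{DM}}
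\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Motivic complexes in characteristic $p$\\ without the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Milne and Ramachandran showed that, over a finite field, the Tate conjecture
and the equality of rational and numerical equivalence together give a good
theory of motivic complexes. We remove the Tate conjecture and allow any base
field of characteristic $p$. A tannakian category of mixed motives whose
derived category computes the Chow groups exists over one such field, or over
all of them, if and only if rational and numerical equivalence agree over
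$\Fp$. We find the exact condition for each further $K$-group, and we show
that the category of mixed motives itself needs only the equality of
homological and numerical equivalence over $\Fp$. When rational and numerical
equivalence agree over $\Fp$, the algebra of correspondences at the generic
point is semisimple for every irreducible variety of characteristic $p$.
\end{abstract}

\tableofcontents

\subsubsection*{Introduction}

Beilinson has conjectured that over each field there is a tannakian category
of mixed motives whose derived category computes the Chow groups, and more
generally the $K$-groups, of algebraic varieties. For a finite field, Milne and
Ramachandran (2009, Theorems 4.2 and 5.3) found what this amounts to when the
fundamental group of the category is required to be the Weil-number group. The
category then exists exactly when the Tate conjecture holds and rational
equivalence equals numerical equivalence. The Tate conjecture has recently been
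proved for abelian varieties over finite fields, but it is open already for
surfaces (see Milne 2026).

Here we drop the requirement on the fundamental group, and we allow the base to
be any field of characteristic $p$. The Tate conjecture then disappears. What
remains is a condition on the smooth projective varieties over $\Fp$, and it
depends only on which $K$-groups the category is asked to compute
(Theorem \ref{main}):
\begin{center}
\begin{tabular}{l|l}
groups computed & necessary and sufficient condition over $\Fp$\\ \hline
$K_n$ for $n<0$ (they vanish) & $\mathrm{hom}=\mathrm{num}$\\
$K_n$ for $n\le 0$ & $\mathrm{rat}=\mathrm{num}$\\
$K_n$ for $n\le m$ & $\mathrm{rat}=\mathrm{num}$, and $K_n\otimes\Q=0$ for $0<n\le m$.
\end{tabular}
\end{center}
In each case the triangulated category can be taken to be the derived category
of a tannakian category over $\Q$. The Tate conjecture serves only to identify
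its fundamental group, and it does so over every finitely generated field
(Theorem \ref{props}). In particular, the equality of rational and numerical
equivalence over $\Fp$ gives, over every field of characteristic $p$,
Beilinson's formula for the Chow groups in terms of Yoneda extensions
(Corollary \ref{formula}) and the semisimplicity of his algebra of
correspondences at the generic point (Theorem \ref{generic}).

The closest earlier results are the following. When the base field is itself
finite, the sufficiency of the conditions is formal, and for $m=\infty$ it is
recorded in Kahn 2012, 10.5.1, and Kelly 2016, Theorem 36. Consequences of the
Tate and Beilinson conjectures, taken together, are collected in Kahn 2005.
Hanamura (1999) obtains a motivic $t$-structure from several conjectures over
the base field in question. In the other direction, Beilinson (2012) shows that
a motivic $t$-structure forces the pure motives to be semisimple in
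characteristic zero. His proof uses the Hodge index theorem, and in
characteristic $p$ semisimplicity is an extra hypothesis in Bondarko 2015. Our
proof (Theorem \ref{homnum}) uses no positivity. Tubach (2023) shows, in
characteristic zero, that Voevodsky's category is the derived category of its
heart if motivic $t$-structures exist.

For the construction, we regard numerical equivalence over $\Fp$ as a
commutative algebra $B$ in Voevodsky's category, and we take modules over $B$
on other bases. Each question about such modules can be pushed forward to
$\Fp$, where the category is semisimple.

None of the conditions in the table is known to hold. One would like to show
that the second implies the third, so that the full theory would rest on the
single conjecture $\mathrm{rat}=\mathrm{num}$. We have not been able to do
this. Section 7 contains what we can prove in this direction.

\subsubsection*{Notations}

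Throughout, $k=\Fp$, $F$ is a field of characteristic $p$, and $l\ne p$ is a
fixed prime. Varieties are geometrically reduced. Chow groups and $K$-groups are
tensored with $\Q$, and $K_n(X)^{(j)}$ is the eigenspace of weight $j$ for the
Adams operators. For a variety $X$ over $F$ we put
$H_l^i(X)=H^i_{\mathrm{et}}(X_{\bar F},\Ql)$, and $\mathrm{hom}$ denotes the
corresponding equivalence relation. For a $k$-scheme $U$ we put
$\bar U=U_{\bar k}$.

We write $\Mrat(F)$, $\Mhom(F)$, $\Mnum(F)$ for Grothendieck's categories of
motives, $h$ for the contravariant functor to them, and $\LL$ for the Lefschetz
motive. The category $\Mnum(F)$ is semisimple (Jannsen 1992). We do not modify
the commutativity constraint. Thus $H_l$ is a tensor functor to graded vector
spaces with the Koszul rule, and $H_l(\LL)$ lies in degree $2$. A motive $M$ has
\emph{weight} $w$ if $H_l(M)$ lies in degree $w$. We put
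$M\tw{j}=M\otimes\LL^{-j}$, so that $CH^j(X)=\Hom(\one,hX\tw{j})$.

Tensor functors are symmetric monoidal, and all $t$-structures are bounded. The
\emph{full Tate conjecture} over a finite field is the surjectivity of the
$l$-adic cycle maps onto the Galois invariants, together with
$\mathrm{hom}=\mathrm{num}$, for all smooth projective varieties.

\section{Triangulated motivic categories}

Let $m$ be an integer $\ge-1$ or $\infty$.

\begin{definition}\label{depth}
A \emph{triangulated motivic category of depth $m$} over $F$ is a rigid tensor
triangulated $\Q$-category $\cD$, together with a tensor functor
$R\colon\Mrat(F)\to\cD$ and isomorphisms
\begin{equation}\label{axiom}
K_n(X)^{(j)}\longrightarrow\Hom_{\cD}(\one,R(hX\tw{j})[-n]),\qquad n\le m,
\end{equation}
for all smooth projective $X$ and all $j$. These are to be natural for
correspondences, and for $n=0$ they are to be the maps defined by $R$.
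\end{definition}

Depth $-1$ means that $\Hom(RM,RM'[n])=0$ for $n>0$, and depth $0$ adds that $R$
is fully faithful. Since $R(hX\tw{j})=R(hX)(j)[2j]$, depth $\infty$ is the notion
studied in Milne and Ramachandran 2009, \S4. The next definition is also theirs,
stated for our fixed $l$.

\begin{definition}\label{adm}
A $t$-structure on $\cD$, with heart $\cD^\heartsuit$, is \emph{admissible} if
\begin{enumerate}
\item[(a)] $\cD^{\le0}$ and $\cD^{\ge0}$ are stable under $\otimes$ and are
exchanged by duality;
\item[(b)] $M\mapsto H^*(RM)$ is a tensor functor to the graded objects of
$\cD^\heartsuit$, and $M\mapsto\bigoplus_iH^i(RM)$ factors through a fully
faithful functor $\bar R\colon\Mhom(F)\to\cD^\heartsuit$;
\item[(c)] the K\"unneth projectors are algebraic, and $H^i(RM)$ is the image
under $\bar R$ of the part of $M$ of weight $i$.
\end{enumerate}
\end{definition}

We do not assume that the heart is tannakian, or that $\cD$ has an enhancement
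or a realization.

\begin{plain}
We let $(C_m)$ denote the following statement about all smooth projective
varieties $X$ over $k=\Fp$:
\begin{itemize}
\item homological equivalence equals numerical equivalence on $X$;
\item if $m\ge0$, rational equivalence equals numerical equivalence on $X$;
\item $K_n(X)=0$ for $0<n\le m$.
\end{itemize}
Thus $(C_{-1})$ is one of the standard conjectures, $(C_0)$ is Beilinson's
conjecture, and $(C_\infty)$ adds Parshin's conjecture. A variety over a finite
extension of $k$ can be viewed over $k$, and so $(C_m)$ implies the same
statement over each finite field of characteristic $p$.
\end{plain}

\begin{theorem}\label{main}
For each $m$, the following are equivalent.
\begin{enumerate}
\item[(a)] Condition $(C_m)$ holds.
\item[(b)] Over some field of characteristic $p$, there is a triangulated
motivic category of depth $m$ with an admissible $t$-structure.
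\item[(c)] For every field $F$ of characteristic $p$, there is a tannakian
category $\MM(F)$ over $\Q$ such that $D^b(\MM(F))$ is a triangulated motivic
category of depth $m$ whose standard $t$-structure is admissible.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{props}
Assume $(C_{-1})$. The categories $\MM(F)$ can be chosen, independently of $m$,
to have the following properties.
\begin{enumerate}
\item[(a)] The semisimple objects of $\MM(F)$ form the category $\Mnum(F)$.
Each object has a functorial finite filtration $W$ such that $\Gr^W_w$ is
semisimple of weight $w$.
\item[(b)] The functor $R$ extends to a triangulated tensor functor
\[
\DM_{\mathrm{gm}}(F)\longrightarrow D^b(\MM(F))
\]
on Voevodsky's category, and hence to all varieties. The $l$-adic realization
is the composite of this functor with a $t$-exact tensor functor, which gives a
fibre functor $\omega$ on $\MM(F)$. The displayed functor is an equivalence if
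and only if $(C_\infty)$ holds.
\item[(c)] $\Ext^s_{\MM(F)}=0$ for $s>\trdeg(F/k)$.
\item[(d)] Let $F$ be finitely generated. The image of
$\Gal(F^{\mathrm{sep}}/F)$ is Zariski dense in $\underline{\Aut}^\otimes(\omega)$
if and only if the full Tate conjecture holds over $k$.
\end{enumerate}
\end{theorem}

The Tate conjecture and $(C_0)$ together imply $(C_\infty)$ (Geisser 1998, 3.3).
For $F$ finite, (a) and (c) say that $\MM(F)=\Mnum(F)$, and the closure of the
Galois group in (d) is the Weil-number group (Milne and Ramachandran 2009, 2.2).
Thus the case in which $F$ is finite and $m=\infty$ gives back their criterion.

In Theorem \ref{main}, (c) trivially implies (b). We prove that (b) implies (a)
in \S2, and the remaining statements in \S\S3--5.

\section{Consequences of an admissible $t$-structure}

In this section, $\cD$ is a triangulated motivic category of depth $m$ over $F$
with an admissible $t$-structure. Its heart is a rigid abelian tensor category
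with $\End(\one)=\Q$. Therefore $\otimes$ is exact on it and $\one$ is simple
(Deligne and Milne 1982, 1.16, 1.17).

\begin{lemma}\label{split}
Let $e$ be an endomorphism of an object $C$ of a category with $t$-structure.
\begin{enumerate}
\item[(a)] If $H^i(e)=0$ for all $i$, then $e$ is nilpotent.
\item[(b)] If $H^i(e)=1$ for $i\le a$ and $H^i(e)=0$ for $i>a$, then the triangle
$\tau_{\le a}C\to C\to\tau_{>a}C$ splits.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e^N$ is zero on $\tau_{\le a}C$ and on $\tau_{>a}C$, then $e^{2N}=0$. This
gives (a) by induction on the number of nonzero $H^i(C)$. In (b), $e$ is
invertible on $\tau_{\le a}C$ and nilpotent on $\tau_{>a}C$. It commutes with the
boundary map $\tau_{>a}C\to(\tau_{\le a}C)[1]$, which must therefore be zero.
\end{proof}

\begin{lemma}\label{orth}
If $M\in\Mhom(F)$ has weight $0$, then $\Hom_{\cD}(\bar RM,\one[n])=0$ for $n>0$.
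\end{lemma}

\begin{proof}
The dual $M^\vee$ is a factor of the part of weight $0$ of some $hX\tw{j}$. Sums
of K\"unneth projectors lift to endomorphisms of the Chow motive $hX\tw{j}$, and
so Lemma \ref{split} shows that $R(hX\tw{j})$ is the sum of its shifted
cohomology objects. Hence $\bar R(M^\vee)$ is a factor of $R(hX\tw{j})$, and the
group in question is a factor of $K_{-n}(X)^{(j)}=0$.
\end{proof}

\begin{theorem}\label{homnum}
Homological equivalence equals numerical equivalence over $F$.
\end{theorem}

\begin{proof}
A cycle that is not homologically trivial defines a nonzero map
$z\colon\one\to M$ in $\Mhom(F)$, with $M$ of weight $0$. We have to show that
$z$ has a left inverse. Let $T=\bar RM$ and $r=\dim H_l(M)$. As $\one$ is simple,
$\bar R(z)$ fits into an exact sequence
\begin{equation}\label{ext}
0\to\one\to T\to Q\to0
\end{equation}
in the heart. The induced filtration on $\bigwedge^{i+1}T$ has quotients
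$\bigwedge^a\one\otimes\bigwedge^{i+1-a}Q$, and these vanish for $a\ge2$. Thus
there are exact sequences
\[
0\to\textstyle\bigwedge^iQ\to\bigwedge^{i+1}T\to\bigwedge^{i+1}Q\to0 .
\]
Now $\bigwedge^{i+1}T=\bar R(\bigwedge^{i+1}M)$, and so
$\Hom(\bigwedge^{i+1}T,\one[i])=0$ for $i\ge1$ by Lemma \ref{orth}. The boundary
maps therefore give injections
\[
\Hom(Q,\one[1])\hookrightarrow\Hom(\textstyle\bigwedge^2Q,\one[2])
\hookrightarrow\cdots\hookrightarrow\Hom(\bigwedge^rQ,\one[r]).
\]
Since $H_l$ is faithful on $\Mhom(F)$, we have $\bigwedge^{r+1}M=0$. Hence
$\bigwedge^{r+1}T=0$, and its subobject $\bigwedge^rQ$ is zero. It follows that
$\Hom(Q,\one[1])=0$, and so (\ref{ext}) splits. As $\bar R$ is fully faithful,
$z$ has a left inverse.
\end{proof}

\begin{proposition}\label{nec}
Condition $(C_m)$ holds.
\end{proposition}

\begin{proof}
Let $X$ be smooth and projective over $k$. Homological and numerical triviality
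are both unaffected by extension of the base field, and so Theorem \ref{homnum}
gives $(C_{-1})$.

Let $0\le n\le m$ and $z\in K_n(X)^{(j)}$. If $n=0$, assume that $z$ is
homologically trivial. We have to show that $z=0$. The map $K_n(X)\to K_n(X_F)$
is injective, because $F$ is a filtered union of smooth $k$-algebras, each of
these has a point in a finite extension of $k$, and we can apply the transfer.
Let $C=R(hX_F\tw{j})$, and regard $z_F$ as a map $\one\to C[-n]$. Its composite
with $C[-n]\to(\tau_{\ge0}C)[-n]$ is zero. For $n>0$ this holds for degree
reasons, and for $n=0$ it holds because $\bar R(z_F)=0$. Hence $z_F$ factors
through $(\tau_{<0}C)[-n]$.

Let $\varpi$ be the Frobenius endomorphism of $X$, and let $P(T)$ be its
characteristic polynomial on $\bigoplus_{i<2j}H^i_l(X)$. By Deligne's theorem,
$P(T)\in\Q[T]$ and $P(p^j)\ne0$. By \ref{adm}(b,c), $P(\varpi)$ acts as zero on
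the cohomology of $\tau_{<0}C$, and so a power of it kills $z_F$
(Lemma \ref{split}). On the other hand, $\varpi$ acts on $K_n(X)^{(j)}$ as $p^j$
(Soul\'e 1985, 8.1). Therefore $z=0$.
\end{proof}

\begin{nt}
Theorem \ref{homnum} and its proof hold in every characteristic. Ancona (2017,
\S5) splits a triangle built from a motive of rank two in order to deduce
$\mathrm{hom}=\mathrm{num}$ for abelian varieties over finite fields from a
conservativity hypothesis. The use of Frobenius in Proposition \ref{nec} goes
back to Soul\'e; see Geisser 1998 and Milne and Ramachandran 2009, 4.2.
\end{nt}

\section{Numerical equivalence as an algebra}

From now on we assume $(C_{-1})$.

\begin{plain}\label{facts}
Let $S$ be a separated scheme of finite type over a field of characteristic $p$.
We write $\DM(S)$ for the $\infty$-category of motives over $S$ with rational
coefficients, and $\DM_c(S)$ for its subcategory of compact objects. We use the
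following facts. For (M1) and (M2), see Cisinski and D\'eglise 2019, \S\S14--16.
For (M3), see Cisinski and D\'eglise 2016, \S7.2, and Richarz and Scholbach 2020,
\S2.
\begin{enumerate}
\item[(M1)] $\DM(S)$ is a compactly generated stable tensor $\infty$-category.
The tensor functors $f^*$ preserve compact objects. Their right adjoints $f_*$
commute with colimits, and preserve compact objects when $f$ is of finite type.
If $S$ is a filtered limit of such schemes $S_\alpha$ with affine transition
maps, then $\DM_c(S)=\varinjlim\DM_c(S_\alpha)$.
\item[(M2)] For $S$ regular, $\Hom(\one,\one(j)[2j-n])\simeq K_n(S)^{(j)}$, and
this is zero for $n<0$. For a field, $\DM_c(F)=\DM_{\mathrm{gm}}(F)$. The rule
that sends $f\colon X\to\Spec F$ to $f_*\one$ extends to a fully faithful tensor
functor on $\Mrat(F)$, whose image generates $\DM_c(F)$ as a thick subcategory.
(The last point uses de Jong 1996. Neither category changes under a purely
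inseparable extension of $F$.)
\item[(M3)] There are tensor functors of $\infty$-categories
$r\colon\DM_c(S)\to D^b_c(S,\Ql)$ that commute with $f^*$, commute with $f_*$ for
$f$ of finite type, and induce $H_l$ on Chow motives. We extend them to
ind-objects.
\end{enumerate}
\end{plain}

\subsection*{The algebra $B$}

For a small additive tensor $\infty$-category $\cC$, let $\cP(\cC)$ be the
category of additive presheaves of spectra on $\cC$. It is the universal
presentable stable tensor $\infty$-category that receives an additive tensor
functor from $\cC$. The objects of $\cC$ form a family of compact generators, and
the mapping spectra between them are connective (see Sosnilo 2019 and Aoki 2020).

Take $\cC$ to be the full subcategory of $\DM(k)$ whose objects are the Chow
motives. By (M2), these are compact generators with connective mapping spectra,
and so $\cP(\cC)\to\DM(k)$ is an equivalence. The functor
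$\cC\to\Mrat(k)\to\Mnum(k)$ therefore extends to a tensor functor
\[
t\colon\DM(k)\longrightarrow\cP(\Mnum(k))
\]
that preserves colimits. Let $t_*$ be its right adjoint, and put
\[
B=t_*\one .
\]
This is a commutative algebra in $\DM(k)$. By adjunction, for a Chow motive $C$,
\begin{equation}\label{homB}
\Hom(C,B[n])=
\begin{cases}
\Hom_{\Mnum(k)}(C,\one)&\text{if }n=0,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

Call $M\in\DM(k)$ \emph{$a$-connective} if $\Hom(C,M[-n])=0$ for all Chow motives
$C$ and all $n<a$. The $a$-connective objects of $\cP(\cC)$ are those generated
under colimits by $\cC[a]$. Hence the tensor product of an $a$-connective object
and a $0$-connective object is $a$-connective.

\begin{lemma}\label{compare}
Assume $(C_m)$. Let $a\colon Y\to\Spec k$ be a smooth variety, and let
$M=a_*\one(j)[2j]$. Then
\[
K_n(Y)^{(j)}=\Hom(\one,M[-n])\longrightarrow\Hom(\one,B\otimes M[-n])
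\]
is bijective for $n\le m$ and surjective for $n=m+1$. If $m=\infty$, then
$B=\one$.
\end{lemma}

\begin{proof}
Let $I$ be the fibre of $\one\to B$. By (M2) and (\ref{homB}), the group
$\Hom(C,I[-n])$ is zero for $n<0$. For $n=0$ it is the group of numerically
trivial maps $C\to\one$, and for $n>0$ it is a factor of $K_n$ of a smooth
projective variety. Thus $I$ is $(m+1)$-connective, and it is zero if $m=\infty$.
The object $M$ is $0$-connective, because the negative $K$-groups of $Y\times X$
vanish for $X$ smooth and projective. Hence $I\otimes M$ is $(m+1)$-connective,
and the statement follows from the long exact sequence.
\end{proof}

\begin{lemma}\label{aug}
There is a homomorphism of commutative algebras $\varepsilon\colon r(B)\to\Ql$ in
$\mathrm{Ind}\,D^b_c(k,\Ql)$.
\end{lemma}

\begin{proof}
Let $C$ and $C'$ be Chow motives over $k$, and let $V^i=H^i_l(C^\vee\otimes C')$.
There are exact sequences
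\[
0\to H^1(k,V^{-n-1})\to\Hom(rC,rC'[-n])\to H^0(k,V^{-n})\to0 .
\]
As $V^i$ has Frobenius weight $i$, the middle group is zero for $n>0$, and it
embeds in $V^0$ for $n=0$. Hence the objects $rC$ span an ordinary tensor
category inside $D^b_c(k,\Ql)$, and the tensor functor $r|\cC$ factors through
$\Mhom(k)=\Mnum(k)$. By the universal property of $\cP$, we have
$r\simeq\bar r\circ t$ for a tensor functor $\bar r$. Take $\varepsilon$ to be the
image under $\bar r$ of the counit $tt_*\one\to\one$.
\end{proof}

\subsection*{Modules over $B$}

For $S$ as in \ref{facts}, let $B_S$ be the inverse image of $B$ on $S$, and let
$\cD(S)$ be the category of compact $B_S$-modules in $\DM(S)$. It is generated as
a thick subcategory by the modules $M_B=B_S\otimes M$ with $M\in\DM_c(S)$, and
\[
\Hom_{\cD(S)}(M_B,M'_B)=\Hom_{\DM(S)}(M,B_S\otimes M').
\]
Since $B$ is a filtered colimit of compact objects, the limit formula in (M1)
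holds also for $\cD$. Using $\varepsilon$, we define
\[
\rho(N)=r(N)\otimes_{r(B_S)}\Ql .
\]
Then $\rho(M_B)\simeq r(M)$. Thus $\rho$ is a tensor functor
$\cD(S)\to D^b_c(S,\Ql)$, and it commutes with inverse images.

\begin{lemma}\label{push}
For $f\colon S\to S'$ of finite type, $f_*$ maps $\cD(S)$ into $\cD(S')$ and
commutes with $\rho$.
\end{lemma}

\begin{proof}
The object $B$ is a filtered colimit of dualizable objects, and $f_*$ commutes
with colimits. Hence the projection formula gives $(f_*M)_B\simeq f_*(M_B)$. By
(M1) and (M3), $f_*N$ is therefore compact, and the canonical map
$\rho f_*N\to f_*\rho N$ is an isomorphism, whenever $N=M_B$. The objects $N$ with
these two properties form a thick subcategory.
\end{proof}

\begin{proposition}\label{key}
\leavevmode
\begin{enumerate}
\item[(a)] In $\cD(k)$, every nonzero map $\one\to N$ has a left inverse, and
every nonzero map $N\to\one$ has a right inverse.
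\item[(b)] For a variety $U$ over $k$ and $N\in\cD(U)$, the map
$\Hom(\one,N)\to H^0(\bar U,\rho N)$ is injective.
\item[(c)] Let $N\to N'$ be a map in $\cD(U)$. A map $\one\to N'$ lifts to $N$ if
its class lifts to $H^0(\bar U,\rho N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (\ref{homB}), the factors of the modules $C_B$, with $C$ a Chow motive, form
a copy of the semisimple category $\Mnum(k)$ in $\cD(k)$, and there are no nonzero
maps between distinct shifts of this copy. It generates $\cD(k)$. Hence every
object of $\cD(k)$ is a finite sum of shifts of simple numerical motives, which
proves (a). Statement (b) for $U=\Spec k$ follows, because $\rho$ preserves split
monomorphisms. The general case reduces to this one on pushing $N$ forward to
$\Spec k$ (Lemma \ref{push}). For (c), apply (b) to the cone of $N\to N'$.
\end{proof}

\begin{nt}
The functor $t$ is the numerical weight complex of Bondarko 2009. Lemma \ref{aug}
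is an instance of the principle that purity implies formality (cf.\ Cirici and
Horel 2020). In characteristic zero, Nori's motives are described as modules
over an algebra in $\DM$ in Tubach 2023, by a method due to Ayoub.
\end{nt}

\section{The category of pure motives}

By a \emph{model} of $F$ we mean a scheme $U=\Spec A$, where $A\subset F$ is a
smooth $k$-algebra. We write $a\colon U\to\Spec k$ for the structure map. The
models form a filtered system with limit $\Spec F$. Hence the objects and maps
of $\cD(F)$ extend to some model. Let
\[
R\colon\Mrat(F)\to\cD(F),\qquad RM=M_B,
\]
and let $\omega\colon\cD(F)\to D^b(\Ql)$ be the geometric stalk of $\rho$. The
category $\cD(F)$ is generated by the objects $RM$, and so it is rigid.

\begin{proposition}\label{isdepth}
The functor $R$ is full. If $(C_m)$ holds, then $\cD(F)$ is a triangulated
motivic category of depth $m$.
\end{proposition}

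\begin{proof}
Extend $X$ to a smooth projective family $f\colon\cX\to U$ over a model. With
$M=a_*f_*\one(j)[2j]$, we have
\[
\Hom_{\cD(U)}\bigl(\one,(f_*\one(j)[2j])_B[-n]\bigr)=\Hom_{\DM(k)}(\one,B\otimes M[-n]).
\]
Apply Lemma \ref{compare} with $Y=\cX$, and pass to the limit over $U$. Fullness
is the surjectivity for $n=0$.
\end{proof}

We shall need two theorems of Deligne on a smooth projective family
$f\colon\cX\to U$. The Leray spectral sequence of $f$ over $\bar U$ degenerates
(Deligne 1968, together with Deligne 1980, 4.1.1), and the sheaves $R^if_*\Ql$ are
semisimple on $\bar U$ (Deligne 1980, 3.4.1).

\begin{proposition}\label{standard}
Over $F$, the K\"unneth projectors are algebraic, and homological equivalence
equals numerical equivalence.
\end{proposition}

\begin{proof}
Let $X$ be smooth and projective of pure dimension $d$, and extend it to
$f\colon\cX\to U$. Put $N_j=(f_*\one(j)[2j])_B$, so that $N_j^\vee=N_{d-j}$. By
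Lemma \ref{compare}, every map $\one\to N_j$ comes from $CH^j(\cX)$. By the
degeneration, the map
\begin{equation}\label{leray}
H^0(\bar U,\rho N_j)\longrightarrow H^0(\bar U,R^{2j}f_*\Ql(j))
\end{equation}
is surjective. Choose a closed point $i\colon x\to U$. Every connected component
of $\bar U$ contains a point over $x$.

A K\"unneth projector is a global section of the lisse sheaf attached to
$\cX\times_U\cX$, and its restriction to $x$ is algebraic (Katz and Messing
1974). Let $N$ be the object $N_d$ for the family $\cX\times_U\cX$, and apply
Proposition \ref{key}(c) to $N\to i_*i^*N$. By (\ref{leray}), we obtain a cycle on
$\cX\times_U\cX$ whose class is the K\"unneth projector at the points over $x$.
Its class is then the K\"unneth projector on every fibre.

Now let $z\in CH^j(X)$ be homologically nontrivial. We may suppose that it
extends to $\cX$. Consider the composite
\[
u\colon a_*N_j^\vee\xrightarrow{\ z^\vee\ }a_*\one\longrightarrow a_*i_*\one
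\xrightarrow{\ \mathrm{trace}\ }\one
\]
in $\cD(k)$. On $H^0(\bar U,\rho N_j^\vee)$, it sends a class $y$ to the sum of the
intersection numbers $z\cdot y$ on the fibres over $x$. By semisimplicity, there
is a section $y$ of $R^{2d-2j}f_*\Ql(d-j)$ on $\bar U$ with $z\cdot y=1$ on every
fibre, and $y$ lifts by (\ref{leray}). Thus $u\ne0$, and so $u$ has a right inverse
by Proposition \ref{key}(a). This right inverse comes from a cycle
$z'\in CH^{d-j}(\cX)$. The intersection number $z\cdot z'$ is nonzero on the fibre
at $x$, and hence on $X$.
\end{proof}

For $w\in\mathbb{Z}$, let $\cA_w\subset\cD(F)$ be the full subcategory whose
objects are the direct factors $S$ of objects $RM[w]$ such that $\omega(S)$ lies
in degree $0$.

\begin{proposition}\label{pure}
\leavevmode
\begin{enumerate}
\item[(a)] Every $RM$ is a finite sum $\bigoplus_wS_w[-w]$ with $S_w\in\cA_w$.
\item[(b)] The functor $\omega$ identifies $\cA_w$ with the category of numerical
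motives of weight $w$.
\item[(c)] Let $S\in\cA_w$ and $S'\in\cA_{w'}$. Then $\Hom(S,S'[s])=0$ in each of
the following cases: $s<0$; \ $s=0$ and $w\ne w'$; \ $s>w-w'$; \ $s>\trdeg(F/k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $R$ is full, $\omega$ defines a surjection
\begin{equation}\label{nil}
\End(RM)\longrightarrow\End_{\Mhom(F)}(M).
\end{equation}
Its kernel is a nil ideal. To see this, we may take $M=hX\tw{j}$. An element $e$
of the kernel extends to an endomorphism of $N_j$ over some model $U$. The
cohomology sheaves of $\rho N_j$ are lisse and $U$ is connected, and so $\rho(e)$
is zero on them. Hence $\rho(e)$ is nilpotent (Lemma \ref{split}). By
Proposition \ref{key}(b), applied to $N_j^\vee\otimes N_j$, so is $e$. It follows
that finite families of orthogonal idempotents lift along (\ref{nil}). On lifting
the K\"unneth projectors, we get (a).

An object $S$ of $\cA_w$ is cut out by an idempotent in some $\End(RM)$, and so
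it determines a homological motive $\sigma$ of weight $w$ with
$\omega(S)=H_l^w(\sigma)$. By what we have just shown, every $\sigma$ of weight $w$
arises in this way. Extend $S$ and $S'$ to a model $U$, as factors of shifts of
objects $N_j$. Then $\mathcal{L}=\rho(S^\vee\otimes S')$ is a lisse sheaf, pure of
weight $w'-w$. By Proposition \ref{key}(b),
\[
\Hom_{\cD(U)}(S,S'[s])\hookrightarrow H^s(\bar U,\mathcal{L})^{\Gal(\bar k/k)} .
\]
The group on the right is zero for $s<0$, and also for $s>\dim U$ because $U$ is
affine. For $s=0$ it embeds in $\Hom(\omega S,\omega S')$, and it is zero unless
$w=w'$. Now pass to the limit over $U$. This proves three of the four cases of
(c). The case $s>w-w'$ holds because $\cD(F)$ has depth $-1$.

Finally, when $w=w'$, we have shown that $\Hom(S,S')$ embeds in
$\Hom(\omega S,\omega S')$. Its image is $\Hom(\sigma,\sigma')$ because $R$ is full.
Together with Proposition \ref{standard}, this proves (b).
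\end{proof}

\begin{nt}
The proof of Proposition \ref{standard} is a form of the deformation principle in
Andr\'e 1996. For the use of the cohomology of a model to filter the cycles on the
generic fibre, compare Jannsen 1994.
\end{nt}

\section{The motivic $t$-category}

Let $\MM(F)$ be the smallest subcategory of $\cD(F)$ that contains all the
$\cA_w$ and is stable under extensions.

\begin{proposition}\label{tstr}
The category $\MM(F)$ is the heart of an admissible $t$-structure on $\cD(F)$. It
is tannakian over $\Q$, and it has property \ref{props}(a). An object $N$ lies in
$\cD(F)^{\le0}$ (resp.\ $\cD(F)^{\ge0}$) if and only if $\omega(N)$ lies in degrees
$\le0$ (resp.\ $\ge0$).
\end{proposition}

\begin{proof}
We use the following criterion (Bondarko 2012, Theorem 1.2.1).
\begin{quote}
Let a triangulated category be generated, under shifts and cones, by semisimple
abelian subcategories $\cA_w$. Suppose that $\Hom(\cA_w,\cA_{w'}[s])=0$ whenever
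$s<0$, or $s>w-w'$, or $s=0$ and $w\ne w'$. Then the closure of the $\cA_w$ under
extensions is the heart of a bounded $t$-structure, and its objects have
functorial filtrations $W$ with $\Gr^W_w$ in $\cA_w$.
\end{quote}
By Proposition \ref{pure}, this applies to the triangulated subcategory $\cD'$
generated by the $\cA_w$. Idempotents split in a category with a bounded
$t$-structure (Le and Chen 2007), and so $\cD'$ is thick. It contains all the
$RM$, and hence equals $\cD(F)$. Property \ref{props}(a) now follows from
Proposition \ref{pure}(b,c).

The functor $\omega$ sends the heart into degree $0$, and so it is $t$-exact. The
objects of the heart have finite length, and $\omega$ kills no simple object.
Thus $\omega$ is faithful on the heart, which proves the last statement. Since
$\omega$ is a tensor functor, \ref{adm}(a) follows, and $\MM(F)$ is tannakian with
fibre functor $\omega$. The K\"unneth maps for $H^*$ are isomorphisms, because
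they become so after applying $\omega$. The rest of \ref{adm}(b,c) is contained in
Propositions \ref{standard} and \ref{pure}.
\end{proof}

It follows that extension of the base field is $t$-exact. It follows also, by
d\'evissage from Proposition \ref{pure}(c), that
\begin{equation}\label{cd}
\Hom_{\cD(F)}(N,N'[s])=0\qquad\text{for }N,N'\in\MM(F),\ s>\trdeg(F/k).
\end{equation}
The inclusion of $\MM(F)$ in $\cD(F)$ extends to a tensor functor on bounded
complexes, by the universal property of $\cP$. This functor kills the acyclic
complexes, and so it defines a tensor functor $D^b(\MM(F))\to\cD(F)$.

\begin{theorem}\label{derived}
The functor $D^b(\MM(F))\to\cD(F)$ is an equivalence.
\end{theorem}

\begin{proof}
By Beilinson, Bernstein and Deligne 1982, 3.1.16, the statement is equivalent to
the following: for $A,N\in\MM(F)$ and $s>0$, every map $\xi\colon A\to N[s]$ is
killed by some monomorphism $N\to N'$ in $\MM(F)$.

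We may suppose that $A=\one$. Indeed, if a monomorphism $A^\vee\otimes N\to J$
kills the map $\one\to A^\vee\otimes N[s]$ adjoint to $\xi$, then we can take $N'$
to be the push-out of $A\otimes A^\vee\otimes N\to A\otimes J$ along the evaluation
map $A\otimes A^\vee\otimes N\to N$. We may also suppose that $F$ is finitely
generated, because $N$ and $\xi$ are defined over such a subfield. We argue by
induction on $d=\trdeg(F/k)$. If $d=0$, then $\xi=0$ by (\ref{cd}).

Let $d>0$, and choose a subfield $F_0\subset F$ of transcendence degree $d-1$.
Then $F$ is the function field of an affine curve $\pi\colon C\to\Spec F_0$. After
shrinking $C$, we may suppose that $N$ extends to an object $N_C$ of $\cD(C)$,
that $\xi$ extends, and that $\rho(N_C)$ is a sheaf in degree $0$. Let
$P=\pi_*N_C\in\cD(F_0)$. By Lemma \ref{push}, $\omega(P)$ is the geometric
cohomology of a constructible sheaf on an affine curve. Hence $P$ has cohomology
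only in degrees $0$ and $1$. By the induction hypothesis, $P$ is represented by a
complex $P^0\to P^1$ in $\MM(F_0)$, and so there is a distinguished triangle
\[
P^1[-1]\longrightarrow P\longrightarrow P^0 .
\]
By adjunction, $\xi$ is a composite
\[
\one\xrightarrow{\ \eta_F\ }P_F[s]\xrightarrow{\ c[s]\ }N[s],
\]
where $\eta\colon\one\to P[s]$ is defined over $F_0$ and the subscript $F$ denotes
extension of the base field.

Let $N_1$ be the cone of the composite $P^1_F[-1]\to P_F\to N$. It is an extension
of $P^1_F$ by $N$, and so $N\to N_1$ is a monomorphism in $\MM(F)$. By
construction, $P_F\to N\to N_1$ factors through a map $g\colon P^0_F\to N_1$. By
the induction hypothesis again, the image of $\eta$ in $\Hom(\one,P^0[s])$ is
killed by a monomorphism $P^0\to J$ in $\MM(F_0)$. Let $N'$ be the push-out of
$P^0_F\to J_F$ along $g$. Then $N\to N_1\to N'$ is a monomorphism that kills $\xi$.
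\end{proof}

Propositions \ref{isdepth} and \ref{tstr} and Theorem \ref{derived} show that (a)
implies (c) in Theorem \ref{main}, whose proof is now complete. We turn to
Theorem \ref{props}. Statement (a) is part of Proposition \ref{tstr}, and (c)
follows from (\ref{cd}) and Theorem \ref{derived}.

\paragraph{Statement (b).}
The functors are $M\mapsto M_B$ and $\rho$. If $(C_\infty)$ holds, then $B=\one$ by
Lemma \ref{compare}, and so the first functor is an equivalence. Conversely, if
it is an equivalence, then $\cD(F)$ has depth $\infty$ by (M2), and
Proposition \ref{nec} gives $(C_\infty)$.

\paragraph{Statement (d).}
Write $\Gamma=\Gal(F^{\mathrm{sep}}/F)$, and assume the full Tate conjecture over
$k$. Let $N\in\MM(F)$, and extend it to a model $U$ with function field $F$ on
which $\rho N$ is a lisse sheaf. The object $a_*N$ is a sum of shifts of numerical
motives over $k$. The Tate conjecture and Deligne's theorem on weights give
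\[
\Hom_{\cD(U)}(\one,N)\otimes\Ql=H^0(\bar U,\rho N)^{\Gal(\bar k/k)}=\omega(N)^\Gamma .
\]
Thus every vector of $\omega(N)$ fixed by $\Gamma$ is fixed by
$\underline{\Aut}^\otimes(\omega)$. Each representation of
$\underline{\Aut}^\otimes(\omega)$ embeds in some $\omega(N)$, and so the same is
true in every representation.

Fix $N$. Let $G$ be the image of $\underline{\Aut}^\otimes(\omega)$ in
$GL(\omega N)$, and let $H\subset G$ be the Zariski closure of the image of
$\Gamma$. Let $G'$ and $H'$ be their images in $GL(\omega(\Gr^WN))$. The kernel of
$G\to G'$ is unipotent. The closure $H'_0\subset H'$ of the geometric monodromy
group is normal, and it is reductive by Deligne's semisimplicity theorem. A
subgroup of finite index in $H'/H'_0$ is topologically generated by the Frobenius
element at a closed point of $U$. This element is semisimple, because it is
central in the endomorphism algebra of a numerical motive. Therefore $H'$ is
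reductive. It has the same fixed tensors as $G'$, and so $H'=G'$ (Deligne 1982,
3.1).

By Chevalley's theorem, $H$ is the stabilizer of a line in some representation of
$G$. The character by which $H$ acts on the line is trivial on the unipotent
kernel of $H\to H'=G'$, and so it extends to $G$. After twisting by its inverse,
we may suppose that $H$ fixes the line pointwise. Then $G$ does too, and so
$G=H$.

Conversely, suppose that $\Gamma$ is dense, and let $X$ be smooth and projective
over $k$. A Tate class on $X$ is then a $\Ql$-linear combination of classes of
cycles on $X_F$. On specializing these cycles to a closed point of a model and
taking traces, we see that it is a combination of classes of cycles on $X$.
Together with $(C_{-1})$, this is the full Tate conjecture. \qed

\subsection*{Application}

Put $h^i(X)(j)=H^{i-2j}(R(hX\tw{j}))$, an object of $\MM(F)$.

\begin{corollary}\label{formula}
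Assume that rational equivalence equals numerical equivalence over $\Fp$. Let $X$
be smooth and projective over a field $F$ of characteristic $p$. Then $CH^j(X)$
has a descending filtration, compatible with products and correspondences, such
that $\Fil^0=CH^j(X)$, $\Fil^1$ is the group of numerically trivial classes,
$\Fil^{j+1}=0$, and
\[
\Gr^sCH^j(X)\simeq\Ext^s_{\MM(F)}\bigl(\one,h^{2j-s}(X)(j)\bigr).
\]
Every $z\in\Fil^1$ satisfies $z^{\times n}=0$ for some $n$. In particular,
homological equivalence equals numerical equivalence for every Weil cohomology
over $F$.
\end{corollary}

\begin{proof}
Let $C=R(hX\tw{j})$, so that $CH^j(X)=\Hom(\one,C)$, and put
$\Fil^s=\Hom(\one,\tau_{\le-s}C)$. By Proposition \ref{pure}(a), $C$ is the sum of
its shifted cohomology objects. Hence $\Fil^s$ is a subgroup of $CH^j(X)$, and
$\Gr^s=\Hom(\one,H^{-s}(C)[s])$. This is the stated Yoneda group by
Theorem \ref{derived}. The compatibilities and the descriptions of $\Fil^0$ and
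$\Fil^1$ follow from admissibility.

Let $s>j$ and $i=2j-s$. If $i<0$, then $h^i(X)=0$. Otherwise, by the weak
Lefschetz theorem and semisimplicity, $h^i(X)$ is a factor of $h^i(Y)$ for a
smooth projective $Y$ of dimension $\le i$. (For the existence of smooth
hypersurface sections over a finite field, see Poonen 2004.) Then $\Gr^sCH^j(X)$
is a factor of $\Gr^sCH^j(Y)$, which is zero because $j>i$. The filtration is
finite, and so $\Fil^{j+1}=0$.

For the last assertions, we may suppose that $F$ is finitely generated. Then
$z^{\times n}$ lies in $\Fil^n$, which is zero for $n>\trdeg(F/k)$.
\end{proof}

\begin{nt}
The method of killing cohomology classes along a fibration in curves is that of
Beilinson 1987 and Nori 2002; see also Tubach 2023.
\end{nt}

\section{The $\Q$-algebra of correspondences at the generic point}

In this section we assume $(C_0)$. For an irreducible variety $X$ of dimension
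$n$ over $F$, let
\[
A(X)=\varinjlim_V CH^n(V\times V),
\]
where $V$ runs over the nonempty open subvarieties of $X$. It is an algebra under
composition of correspondences (Beilinson 2002, 1.4).

Call a motive \emph{small} if it is a factor of $hY\oplus(hY\otimes\LL)$ for some
smooth projective $Y$ of pure dimension $n-1$. For $X$ smooth and projective, let
$\bar h^n(X)$ be the sum of the simple factors of $hX$ in $\Mnum(F)$ that are not
small. By the weak Lefschetz theorem, it has weight $n$.

\begin{theorem}\label{generic}
For every irreducible variety $X$ over a field of characteristic $p$, the algebra
$A(X)$ is finite-dimensional and semisimple. If $X$ is smooth and projective,
then $A(X)\simeq\End(\bar h^n(X))$.
\end{theorem}

\begin{proof}
A purely inseparable extension of $F$ changes neither side, and so we may suppose
that $F$ is perfect. First let $X$ be smooth and projective. Then
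$A(X)=\End_{\Mrat}(hX)/J$, where $J$ is spanned by the cycles supported on
$Z\times X$ or on $X\times Z$ for some divisor $Z$.

We claim that $J$ consists of the endomorphisms that factor through a small Chow
motive. Choose an alteration $Y\to Z$ with $Y$ smooth and projective (de Jong
1996). A cycle on $Z\times X$ lifts to $Y\times X$, and so factors through $hY$.
Similarly, a cycle on $X\times Z$ factors through $hY\otimes\LL$. Conversely, maps
$hX\to hY$ and $hY\otimes\LL\to hX$ are given by cycles of dimension $n-1$. These do
not dominate $X$, and so any endomorphism of $hX$ that factors through one of
these maps lies in $J$. This proves the claim.

Since $R$ is now fully faithful, Proposition \ref{pure} shows that each Chow
motive is a sum of lifts of simple numerical motives. It shows also that these
lifts are unique up to isomorphism, and that a Chow motive of a single weight has
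the same endomorphisms as its numerical motive. Thus $hX=N\oplus N'$, where $N$
lifts $\bar h^n(X)$ and $N'$ is small. The projector onto $N'$ lies in $J$. An
endomorphism of $N$ that factors through a small motive is numerically trivial,
and hence zero. Therefore $A(X)\simeq\End(N)\simeq\End(\bar h^n(X))$, which is
finite-dimensional and semisimple.

In general, choose a generically finite dominant rational map $X'\to X$ of degree
$\delta$, with $X'$ smooth, projective and irreducible. At the generic point of
$X$, the composite of its graph with the transpose is $\delta$ times the identity.
Hence $A(X)\simeq eA(X')e$ for an idempotent $e$, and this algebra is
finite-dimensional and semisimple.
\end{proof}

The Tate conjecture is therefore not needed for the semisimplicity of $A(X)$.
It is exactly what is needed to calculate $A(X)$ from Frobenius eigenvalues.
For $X$ over $\mathbb{F}_q$, let $\bar H^n_l(X)$ be the quotient of $H^n_l(X)$ by the
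part on which the eigenvalues are $q$ times algebraic integers.

\begin{proposition}
The full Tate conjecture holds over $\mathbb{F}_q$ if and only if $A(X)$ acts
faithfully on $\bar H^n_l(X)$ for every irreducible smooth projective $X$ over
$\mathbb{F}_q$.
\end{proposition}

\begin{proof}
The necessity is in Milne and Ramachandran 2009, Theorem 6.8. For the
sufficiency, we have to show that a simple motive $\sigma$ having $1$ as a
Frobenius eigenvalue is $\one$. As $\End(\sigma)$ is a division algebra, Frobenius
acts on $\sigma$ as $1$. Choose $X$ of the least dimension $n$ such that some
$\sigma\otimes\LL^j$ is a factor of $hX$. By minimality, this factor is not small.
Hence $n=2j$, and its projector is nonzero in $A(X)$. If $j>0$, the projector acts
as zero on $\bar H^n_l(X)$, contrary to the hypothesis. Thus $n=0$, and $\sigma$ is
a simple Artin motive with trivial Frobenius, that is, $\sigma=\one$.
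\end{proof}

\section{Parshin's conjecture}

By Theorem \ref{main}, the only difference between depth $0$ and depth $\infty$ is
Parshin's conjecture. We do not know whether $(C_0)$ implies it. The following
partial result shows that a counterexample would have dimension at least four.

\begin{proposition}
Assume $(C_0)$. Let $X$ be smooth and projective of pure dimension $d$ over $k$,
and let $n>0$. Then $K_n(X)^{(j)}=0$ unless $2\le j\le d-2$. In particular,
$K_n(X)=0$ if $d\le3$.
\end{proposition}

\begin{proof}
By $(C_0)$, the category $\Mrat(k)$ is semisimple and graded by weight. Frobenius
acts as $p^j$ on $K_n(X)^{(j)}=\Hom_{\DM(k)}(\one,hX\tw{j}[-n])$, and so only the
part $h^{2j}X$ of weight $2j$ contributes to this group. The hard Lefschetz theorem
gives an isomorphism $h^{2j}X\tw{j}\simeq h^{2d-2j}X\tw{d-j}$, and hence
$K_n(X)^{(j)}\simeq K_n(X)^{(d-j)}$. For $j\le1$ and $n>0$, the only group that
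could be nonzero is $K_1(X)^{(1)}=\mathcal{O}(X)^\times\otimes\Q$, and
$\mathcal{O}(X)^\times$ is finite.
\end{proof}

\section*{References}
\begin{small}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Ancona, G. 2017. Conservativity of realizations on motives of abelian type
over finite fields. arXiv:1702.04248.
\item Andr\'e, Y. 1996. Pour une th\'eorie inconditionnelle des motifs.
\emph{Publ. Math. IH\'ES} 83.
\item Aoki, K. 2020. The weight complex functor is symmetric monoidal.
\emph{Adv. Math.} 368.
\item Beilinson, A. 1987. On the derived category of perverse sheaves. In
\emph{$K$-theory, arithmetic and geometry}, Lecture Notes in Math. 1289.
\item Beilinson, A. 2002. Remarks on $n$-motives and correspondences at the
generic point. In \emph{Motives, polylogarithms and Hodge theory, Part I}.
International Press.
\item Beilinson, A. 2012. Remarks on Grothendieck's standard conjectures. In
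\emph{Regulators}, Contemp. Math. 571. arXiv:1006.1116.
\item Beilinson, A., Bernstein, J., and Deligne, P. 1982. Faisceaux pervers.
\emph{Ast\'erisque} 100.
\item Bondarko, M. 2009. Differential graded motives: weight complex, weight
filtrations and spectral sequences for realizations; Voevodsky versus Hanamura.
\emph{J. Inst. Math. Jussieu} 8.
\item Bondarko, M. 2012. Weights and $t$-structures: in general triangulated
categories, for $1$-motives, mixed motives, and for mixed Hodge complexes and
modules. \emph{Homology Homotopy Appl.} 14. arXiv:1011.3507.
\item Bondarko, M. 2015. Mixed motivic sheaves (and weights for them) exist if
`ordinary' mixed motives do. \emph{Compos. Math.} 151. arXiv:1105.0420.
\item Cirici, J. and Horel, G. 2020. Mixed Hodge structures and formality of
symmetric monoidal functors. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53.
\item Cisinski, D.-C. and D\'eglise, F. 2016. \'Etale motives.
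\emph{Compos. Math.} 152.
\item Cisinski, D.-C. and D\'eglise, F. 2019. \emph{Triangulated categories of
mixed motives}. Springer.
\item de Jong, A. J. 1996. Smoothness, semi-stability and alterations.
\emph{Publ. Math. IH\'ES} 83.
\item Deligne, P. 1968. Th\'eor\`eme de Lefschetz et crit\`eres de
d\'eg\'en\'erescence de suites spectrales. \emph{Publ. Math. IH\'ES} 35.
\item Deligne, P. 1980. La conjecture de Weil. II. \emph{Publ. Math. IH\'ES} 52.
\item Deligne, P. 1982. Hodge cycles on abelian varieties. In Lecture Notes in
Math. 900.
\item Deligne, P. and Milne, J. S. 1982. Tannakian categories. In Lecture Notes in
Math. 900.
\item Geisser, T. 1998. Tate's conjecture, algebraic cycles and rational
$K$-theory in characteristic $p$. \emph{$K$-Theory} 13.
\item Hanamura, M. 1999. Mixed motives and algebraic cycles. III.
\emph{Math. Res. Lett.} 6.
\item Jannsen, U. 1992. Motives, numerical equivalence, and semi-simplicity.
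\emph{Invent. Math.} 107.
\item Jannsen, U. 1994. Motivic sheaves and filtrations on Chow groups. In
\emph{Motives}, Proc. Sympos. Pure Math. 55, Part 1.
\item Kahn, B. 2005. Algebraic $K$-theory, algebraic cycles and arithmetic
geometry. In \emph{Handbook of $K$-theory}. Springer.
\item Kahn, B. 2012. The full faithfulness conjectures in characteristic $p$.
arXiv:1209.4322.
\item Katz, N. and Messing, W. 1974. Some consequences of the Riemann hypothesis
for varieties over finite fields. \emph{Invent. Math.} 23.
\item Kelly, S. 2016. Some observations about motivic tensor triangulated geometry
over a finite field. arXiv:1608.02913.
\item Le, J. and Chen, X.-W. 2007. Karoubianness of a triangulated category.
\emph{J. Algebra} 310.
\item Milne, J. S. 2026. On the Hodge, Tate, and standard conjectures for abelian
varieties. arXiv:2612.32557.
\item Milne, J. S. and Ramachandran, N. 2009. Motivic complexes over finite fields
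and the ring of correspondences at the generic point.
\emph{Pure Appl. Math. Q.} 5:1219--1252.
\item Nori, M. 2002. Constructible sheaves. In \emph{Algebra, arithmetic and
geometry (Mumbai, 2000)}. Tata Inst. Fund. Res.
\item Poonen, B. 2004. Bertini theorems over finite fields.
\emph{Ann. of Math.} 160.
\item Richarz, T. and Scholbach, J. 2020. The intersection motive of the moduli
stack of shtukas. \emph{Forum Math. Sigma} 8.
\item Sosnilo, V. 2019. Theorem of the heart in negative $K$-theory for weight
structures. \emph{Doc. Math.} 24.
\item Soul\'e, C. 1985. Op\'erations en $K$-th\'eorie alg\'ebrique.
\emph{Canad. J. Math.} 37.
\item Tubach, S. 2023. On the Nori and Hodge realisations of Voevodsky motives.
arXiv:2309.11999.
\end{list}
\end{small}

\end{document}
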